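\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[numbers]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Stochastic Matching with Few Queries: How Many Tests Does Each Participant Need?}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kidney exchanges and labor platforms must often test a pair of participants before matching them, and can afford few tests per participant. In the stochastic matching problem, each edge of a known weighted graph is realized independently with probability at least $p$. The platform queries a single subgraph of small degree and aims to retain a $1-\varepsilon$ fraction of the expected optimal weight. Order $1/p$ queries per vertex are necessary. Earlier $(1-\varepsilon)$-approximations use a number of queries that is superpolynomial in $1/p$ for weighted graphs, and a power of $1/p$ with an $\varepsilon$-dependent exponent for unweighted graphs.

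We prove that $\operatorname{poly}(1/\varepsilon)/p$ queries per vertex suffice in every weighted graph, bipartite or not. We also show that $\Omega(1/(\varepsilon p))$ queries are necessary. The optimal budget is therefore linear in $1/p$ and polynomial in $1/\varepsilon$. The guarantee extends to independent vertex dropouts, and it can be met for every edge simultaneously. The proof rests on a sensitivity property: one random input of a maximum-score matching affects the matched status of at most two vertices, and affects none unless the matching uses that input before or after the change.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In many matching markets, a pair that looks suitable on paper has to pass a costly test before it can be matched. Examples include a crossmatch in kidney exchange and an interview in a labor market. Tests take time, so they are often commissioned in a single round. The platform must then decide which pairs to test before it learns any outcome.

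The \emph{stochastic matching problem} of \citet{blum2015} formalizes this decision. Each edge of a known graph is realized independently with probability at least $p$. The platform \emph{queries} a subgraph and then selects a maximum-weight matching among the realized edges of that subgraph. The benchmark is the expected optimal weight when every edge is queried. How large must the maximum degree of the queried subgraph be to attain a $1-\varepsilon$ fraction of this benchmark?

Two considerations point to different answers. A participant needs about $1/p$ tests to find even one compatible partner, and one might hope that a comparable budget is enough. However, the partners who remain available to a participant depend on test outcomes throughout the market. If those partners tend to be taken all at once, then a small sample of them is of little use. Earlier work reflects this difficulty. With $O(1/p)$ queries per vertex, the best ratio we know of for weighted graphs is $0.68$ \citep{derakhshan2025}. The ratio $1-\varepsilon$ is known for weighted graphs with a budget superpolynomial in $1/p$ \citep{behnezhad2020weighted}, and for unweighted graphs with a power of $1/p$ whose exponent depends on $\varepsilon$ \citep{azarmehr2025}.

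We show that a budget linear in $1/p$ is enough. The design is the standard one: simulate the market $R$ times and query every edge matched in some simulation. Our main result, Theorem~\ref{thm:main}, shows that this attains the ratio $1-\varepsilon$ in every weighted graph with
\[
    R=O\!\left(\frac{\log(2/\varepsilon)}{\varepsilon^{15}\,p}\right).
\]
For unweighted graphs, the exponent $15$ can be replaced by $4$. If each participant is also present only with probability at least $r$, the budget grows by a factor $r^{-3}$. Conversely, every design needs degree $\Omega(1/(\varepsilon p))$ on some graph. These results determine the dependence on $p$ up to a constant factor and show that the dependence on $1/\varepsilon$ is polynomial. They do not determine the degree of that polynomial.

Our argument adapts an idea that \citet{johari2026} use to bound the variance of estimators in marketplace experiments. In their first-come, first-served market, resampling one participant alters only a bounded number of match statuses. It alters none if that participant is unmatched both before and after. The Efron--Stein inequality then bounds the variance by the number of matches, however long the chains of displaced participants may be.

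First-come, first-served matching is too far from optimal for our purpose, but maximum-score matchings have the same two properties. Moreover, the scores can be calibrated so that the matching reproduces the edge probabilities of any given policy, up to a uniform factor close to one. We obtain a near-optimal matching whose statuses are weakly dependent on average. This limits the extent to which a participant's partners can be taken together.

\paragraph{Organization of the paper.}
Section~\ref{sec:model} describes the market and the query design. Section~\ref{sec:variance} gives the variance bound for match statuses, and Section~\ref{sec:approx} gives the approximation guarantees and the lower bound. Appendices~\ref{app:variance} and~\ref{app:approx} contain the proofs.

\subsection{Related Literature}

Our paper belongs to the literature on nonadaptive stochastic matching. For unweighted graphs, \citet{blum2015} obtained the ratio $1/2-\varepsilon$. Later work reduced the budget and raised the ratio above $1/2$ \citep{assadi2016,assadi2017}, then to $0.656$ \citep{behnezhad2019} and $2/3-\varepsilon$ \citep{assadi2019}, and to $0.731$ in bipartite graphs \citep{behnezhad2022}. The first $(1-\varepsilon)$-approximation with a budget independent of the size of the graph is due to \citet{behnezhad2020}, and \citet{behnezhad2020weighted} extended it to weighted graphs. For the model with vertex dropouts, \citet{farhadi2022} obtained ratios of about $2/3$ without weights and slightly above $1/2$ with weights.

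The closest papers are \citep{azarmehr2025} and \citep{derakhshan2025}, which contain the strongest earlier bounds we know of. The former controls correlations between match statuses through local computation algorithms. The latter reduces the problem to constructing a matching whose statuses satisfy a variance bound. We keep the outline common to this line of work. In particular, the simulation design and the division into crucial and noncrucial edges come from \citep{behnezhad2019}. The fractional matching on vertices left free by the crucial edges follows \citep{behnezhad2020}. The new ingredient is the matching used on the crucial edges, which requires neither locality nor a degree bound.

Our variance argument follows Lemma B.1 and Proposition 4.1 of \citet{johari2026}. We apply it to maximum-score matchings and keep track of which vertices change status. A related stability and variance argument appears in the analysis of greedy online Euclidean matching by \citet{yang2026}. Calibrating scores to prescribed probabilities is a standard convexity argument from discrete choice; see \citet{hofbauer2002}. Finally, our treatment of general weights uses a version of the matching composition lemma of \citet{bernstein2025}, which we prove in the form we need.

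\section{Model and Query Design}
\label{sec:model}

\subsection{Market and realized edges}

\paragraph{Participants and pairs.}
The market is a finite simple graph $(V,E)$ with weights $w_e\ge0$. For $S\subseteq E$, let $\mu(S)$ be the largest weight of a matching contained in $S$, and let $S_v$ be the set of edges of $S$ incident to $v$. For a vector $z$ indexed by edges, we write
\[
    z(S)=\sum_{e\in S}z_e,\qquad
    \ip{w}{z}_S=\sum_{e\in S}w_ez_e,\qquad
    \ip{w}{z}=\ip{w}{z}_E.
\]

\paragraph{Random market primitives.}
Each vertex has a presence indicator $A_v\sim\operatorname{Bernoulli}(r_v)$, and each edge has a compatibility indicator $B_e\sim\operatorname{Bernoulli}(p_e)$. All these indicators are independent. We assume $r_v\ge r>0$ and $p_e\ge p>0$. The set of realized edges is
\[
    \G=\{e=uv\in E:\ A_uA_vB_e=1\}.
\]
The classical problem is the case $r=1$.

\subsection{Policies and the benchmark}

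A \emph{policy} is a possibly randomized rule that observes all the indicators and selects a matching $M\subseteq\G$. Its \emph{marginals} are $q_e=\Pr(e\in M)$. Only present vertices can be matched, so the marginals of every policy satisfy
\begin{equation}
    q(E_v)\le r_v,\qquad v\in V.
    \label{eq:capacity}
\end{equation}
We compare the platform with an arbitrary fixed policy $M$, whose expected weight is $\ip{w}{q}$. When $M$ is a maximum-weight matching of $\G$, this is the usual benchmark $\E[\mu(\G)]$.

\subsection{Query design}

The platform draws $R$ independent copies $M_1,\ldots,M_R$ of $M$ by simulation, independently of the actual market. It queries
\[
    H_R=M_1\cup\cdots\cup M_R,
\]
observes $H_R\cap\G$, and earns $\mu(H_R\cap\G)$. The graph $H_R$ has maximum degree at most $R$. For the usual benchmark, constructing it takes $R$ maximum-weight matching computations. Expectations below include the randomness of the simulations.

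\section{Variance of Match Statuses}
\label{sec:variance}

An arbitrary policy can make the statuses of many vertices strongly dependent. Our first result replaces it by a matching with proportionally reduced marginals, for which this dependence is controlled.

\begin{proposition}[A matching with weakly dependent statuses]
\label{prop:variance}
Let $N$ be a policy with marginals $a$, let $F\subseteq\{e:a_e>0\}$, and let $b=(1-\gamma)a$ for some $\gamma\in(0,1)$. There is a random matching $Z\subseteq\G\cap F$, determined by $(A_v)_{v\in V}$, $(B_e)_{e\in F}$ and independent auxiliary randomness, with the following properties. Write $Y_v=\mathbf 1\{Z\text{ covers }v\}$.
\begin{enumerate}
    \item For every $e\in F$, $\Pr(e\in Z)=b_e$.
    \item There are numbers $I_v\ge0$ with $\sum_vI_v\le12\,b(F)$ such that, for all $c\in\mathbb R^V$,
    \[
        \Var\Bigl(\sum_vc_vY_v\Bigr)\le\sum_vc_v^2I_v.
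    \]
    \item For every $u\in V$, $\sum_v|\Cov(A_u,Y_v)|\le4\,b(F_u)$.
\end{enumerate}
\end{proposition}

The matching $Z$ maximizes a sum of random edge scores. Resampling one input may rearrange $Z$ along a long alternating path, but only the endpoints of that path change status. The number $I_v$ is the expected number of inputs whose resampling changes the status of $v$. It can be large for an individual vertex. Its sum over vertices is at most a constant times the expected size of $Z$, because unused inputs have no effect. This average bound is all that we need.

\section{Approximation}
\label{sec:approx}

\subsection{An upper bound for comparable weights}

We begin with weights that lie within a bounded ratio. For later use, the statement allows a set $J$ of edges that have already been queried, and a second policy $N$ that may use those edges freely.

\begin{proposition}[Approximation with comparable weights]
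\label{prop:comparable}
Fix $\gamma\in(0,1/4]$, $W\ge1$ and $J\subseteq E$. Let $N$ be a policy whose marginals satisfy $a_e\le q_e$ for all $e\notin J$. Suppose the weights on $S=\{e:a_e>0\}$ are positive and within a factor $W$ of one another. If
\begin{equation}
    R\ge\frac{W^2\log(1/\gamma)}{\gamma^4r^3p},
    \label{eq:batch}
\end{equation}
then
\[
    \E\bigl[\mu\bigl((J\cup H_R)\cap\G\cap S\bigr)\bigr]\ge(1-20\gamma)\ip{w}{a}.
\]
\end{proposition}

Edges that $M$ uses often are very likely to be queried, and we match them using $Z$. Each remaining edge carries little probability. The load that these edges place on a vertex is therefore a sum of match statuses with small coefficients. Proposition~\ref{prop:variance} shows that such sums are concentrated at most vertices, so the remaining edges fit into the capacity left by $Z$.

\subsection{An upper bound for general weights}

We now remove the restriction on the weights.

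\begin{theorem}[Approximation with a budget linear in $1/p$]
\label{thm:main}
There is an absolute constant $C$ such that the following holds for every market, every policy $M$ and every $\varepsilon\in(0,1)$. If
\begin{equation}
    R\ge\frac{C\log(2/\varepsilon)}{\varepsilon^{15}r^3p},
    \label{eq:budget}
\end{equation}
then
\[
    \E[\mu(H_R\cap\G)]\ge(1-\varepsilon)\ip{w}{q}.
\]
If all weights are equal, $\varepsilon^{15}$ may be replaced by $\varepsilon^4$.
\end{theorem}

The proof applies Proposition~\ref{prop:comparable} within overlapping ranges of weights and combines the resulting matchings. These ranges appear only in the analysis. The design depends on the weights only through the policy $M$, which yields a stronger conclusion.

\begin{corollary}[Approximation for every edge]
\label{cor:edgewise}
Under \eqref{eq:budget}, there is a randomized rule that observes only $H_R$ and $H_R\cap\G$, selects a matching in $H_R\cap\G$, and includes each edge $e\in E$ with probability at least $(1-\varepsilon)q_e$.
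\end{corollary}

For example, a policy may be chosen to balance match probabilities across groups of patients. Limited testing can then preserve every patient's match probability up to a factor $1-\varepsilon$.

\subsection{A lower bound for every design}

The next result shows that neither the factor $1/p$ nor a polynomial factor in $1/\varepsilon$ can be avoided.

\begin{proposition}[Necessary budget]
\label{prop:lower}
Let $0<p\le1/2$ and $0<\varepsilon<1/16$. There is an unweighted bipartite market with $r=1$ and $p_e=p$ for all $e$ that has the following property. If $H$ is chosen independently of $\G$, has maximum degree at most $\Delta$, and satisfies $\E[\mu(H\cap\G)]\ge(1-\varepsilon)\E[\mu(\G)]$, then
\[
    \Delta\ge\frac1{32\,\varepsilon p}.
\]
\end{proposition}

In the example, all but a fraction of order $\varepsilon$ of the core participants find a private partner. The others must find one another, and the platform cannot tell in advance who they will be.

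\section{Conclusion}

A single round of $\operatorname{poly}(1/\varepsilon)/p$ tests per participant recovers a $1-\varepsilon$ fraction of the value of testing every pair, and the dependence on $p$ is optimal. The analysis requires control of who is matched, but no control of how far a change in partners can travel. The best exponent of $1/\varepsilon$ remains open. It lies between $1$ and $4$ for unweighted graphs, and between $1$ and $15$ for weighted graphs. We also do not know the best dependence on $r$.

\begin{thebibliography}{99}

\bibitem[Assadi and Bernstein(2019)]{assadi2019}
S.~Assadi and A.~Bernstein. Towards a unified theory of sparsification for matching problems. \emph{SOSA}, 2019.

\bibitem[Assadi et al.(2016)]{assadi2016}
S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem with (very) few queries. \emph{EC}, 2016.

\bibitem[Assadi et al.(2017)]{assadi2017}
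S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem: Beating half with a non-adaptive algorithm. \emph{EC}, 2017.

\bibitem[Azarmehr et al.(2025)]{azarmehr2025}
A.~Azarmehr, S.~Behnezhad, A.~Ghafari, and R.~Rubinfeld. Stochastic matching via in-n-out local computation algorithms. \emph{STOC}, 2025.

\bibitem[Behnezhad et al.(2022)]{behnezhad2022}
S.~Behnezhad, A.~Blum, and M.~Derakhshan. Stochastic vertex cover with few queries. \emph{SODA}, 2022.

\bibitem[Behnezhad and Derakhshan(2020)]{behnezhad2020weighted}
S.~Behnezhad and M.~Derakhshan. Stochastic weighted matching: $(1-\varepsilon)$ approximation. \emph{FOCS}, 2020.

\bibitem[Behnezhad et al.(2020)]{behnezhad2020}
S.~Behnezhad, M.~Derakhshan, and M.~Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. \emph{STOC}, 2020.

\bibitem[Behnezhad et al.(2019)]{behnezhad2019}
S.~Behnezhad, A.~Farhadi, M.~Hajiaghayi, and N.~Reyhani. Stochastic matching with few queries: New algorithms and tools. \emph{SODA}, 2019.

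\bibitem[Bernstein et al.(2025)]{bernstein2025}
A.~Bernstein, J.~Chen, A.~Dudeja, Z.~Langley, A.~Sidford, and T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. \emph{SODA}, 2025.

\bibitem[Blum et al.(2015)]{blum2015}
A.~Blum, J.~P. Dickerson, N.~Haghtalab, A.~D. Procaccia, T.~Sandholm, and A.~Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. \emph{EC}, 2015.

\bibitem[Derakhshan and Saneian(2025)]{derakhshan2025}
M.~Derakhshan and M.~Saneian. Query efficient weighted stochastic matching. \emph{ICALP}, 2025.

\bibitem[Edmonds(1965)]{edmonds1965}
J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{Journal of Research of the National Bureau of Standards}, 69B:125--130, 1965.

\bibitem[Efron and Stein(1981)]{efron1981}
B.~Efron and C.~Stein. The jackknife estimate of variance. \emph{Annals of Statistics}, 9:586--596, 1981.

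\bibitem[Farhadi et al.(2022)]{farhadi2022}
A.~Farhadi, J.~Gilbert, and M.~Hajiaghayi. Generalized stochastic matching. \emph{AAAI}, 2022.

\bibitem[Hofbauer and Sandholm(2002)]{hofbauer2002}
J.~Hofbauer and W.~H. Sandholm. On the global convergence of stochastic fictitious play. \emph{Econometrica}, 70:2265--2294, 2002.

\bibitem[Johari and Murthy(2026)]{johari2026}
R.~Johari and A.~Murthy. One-sided randomization in two-sided platform experiments: Which side should be randomized? arXiv preprint, November 2026.

\bibitem[Steele(1986)]{steele1986}
J.~M. Steele. An Efron--Stein inequality for nonsymmetric statistics. \emph{Annals of Statistics}, 14:753--758, 1986.

\bibitem[Yang and Yu(2026)]{yang2026}
M.~Yang and S.~H. Yu. Optimal analysis of Greedy for stochastic online Euclidean matching: Flat torus to the rescue. arXiv:2609.23947, 2026.

\end{thebibliography}

\clearpage
\appendix

\section{Proofs for Section~\ref{sec:variance}}
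\label{app:variance}

We construct $Z$ in two steps. We first choose scores that give the required marginals, and then bound the effect of resampling one input.

Let $(U_e)_{e\in F}$ be independent uniform variables on $[0,1]$, independent of everything else. For $\theta\in\mathbb R^F$, give edge $e$ the score $\theta_e+U_e$. Let $Z_\theta$ be the matching in $\G\cap F$ with the largest total score, where the empty matching is allowed. Two distinct matchings tie with probability zero, so $Z_\theta$ is almost surely unique.

\begin{lemma}[Calibrating the scores]
\label{lem:calibration}
There is $\theta\in\mathbb R^F$ such that $\Pr(e\in Z_\theta)=b_e$ for all $e\in F$.
\end{lemma}

\begin{proof}
Let $\Psi(\theta)$ be the expected total score of $Z_\theta$. The optimal score is a maximum of finitely many affine functions of $\theta$ and is $1$-Lipschitz in each coordinate. When the maximizer is unique, its partial derivative in $\theta_e$ is $\mathbf 1\{e\in Z_\theta\}$. Dominated convergence gives
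\[
    \frac{\partial\Psi}{\partial\theta_e}(\theta)=\Pr(e\in Z_\theta).
\]
The edges of $N\cap F$ with $\theta_e>0$ form a feasible matching, and $U_e\ge0$. Hence $\Psi(\theta)\ge\sum_{e\in F}a_e\theta_e^+$, and
\[
    \Psi(\theta)-\sum_{e\in F}b_e\theta_e
    \ge\sum_{e\in F}a_e\bigl(\gamma\theta_e^++(1-\gamma)\theta_e^-\bigr).
\]
Since $a_e>0$ on $F$, the right side tends to infinity as $\|\theta\|\to\infty$. The continuous function on the left therefore has a minimizer. Its partial derivatives vanish there, which proves the claim.
\end{proof}

Fix this $\theta$ and put $Z=Z_\theta$. The matching is a function of independent \emph{inputs}: one input $A_v$ for each vertex, and one input $(B_e,U_e)$ for each edge of $F$. A matching \emph{uses} an edge if it contains that edge, and uses a vertex if it covers that vertex.

For $\beta\in V\cup F$, let $Z^\beta$ be the matching obtained after replacing input $\beta$ by an independent copy. Let $Y^\beta_v$ be the corresponding statuses, and put $\mathcal D_\beta=\{v:Y_v\ne Y_v^\beta\}$.

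\begin{lemma}[Effect of resampling one input]
\label{lem:sensitivity}
Almost surely, $|\mathcal D_\beta|\le2$. If neither $Z$ nor $Z^\beta$ uses $\beta$, then $Z=Z^\beta$.
\end{lemma}

\begin{proof}
The symmetric difference $Z\triangle Z^\beta$ consists of vertex-disjoint alternating paths and cycles. Suppose a component $\Gamma$ does not contain the edge or vertex $\beta$. Then all its edges are realized, with the same scores, both before and after resampling.

Exchanging along $\Gamma$ turns $Z$ into another feasible matching. By uniqueness, $Z\cap\Gamma$ has strictly larger score than $Z^\beta\cap\Gamma$. The same exchange applied to $Z^\beta$ gives the opposite strict inequality, a contradiction.

Thus every component contains $\beta$. There is at most one component, and there is none if neither matching uses $\beta$. A vertex changes status only if it is an endpoint of a path component.
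\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variance}]
Part 1 is Lemma~\ref{lem:calibration}. Since $Z^\beta$ and $Z$ have the same law, Lemma~\ref{lem:sensitivity} gives
\begin{equation}
    \E|\mathcal D_\beta|\le4\Pr(Z\text{ uses }\beta).
    \label{eq:one-input}
\end{equation}
Define $I_v=\sum_\beta\Pr(v\in\mathcal D_\beta)$. The matching $Z$ uses $|Z|$ edges and $2|Z|$ vertices, so
\[
    \sum_vI_v=\sum_\beta\E|\mathcal D_\beta|\le12\,\E|Z|=12\,b(F).
\]

The Efron--Stein inequality \citep{efron1981,steele1986} states that a square-integrable function $T$ of independent inputs satisfies $\Var(T)\le\frac12\sum_\beta\E[(T-T^\beta)^2]$, where $T^\beta$ is its value after resampling input $\beta$. For $T=\sum_vc_vY_v$, the bound $|\mathcal D_\beta|\le2$ implies
\[
    (T-T^\beta)^2\le2\sum_{v\in\mathcal D_\beta}c_v^2.
\]
Taking expectations and summing over $\beta$ proves part 2.

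For part 3, note that $Y_v^u$ is independent of $A_u$ and has the same law as $Y_v$. Hence $\Cov(A_u,Y_v)=\E[A_u(Y_v-Y_v^u)]$. By \eqref{eq:one-input},
\[
    \sum_v|\Cov(A_u,Y_v)|\le\E|\mathcal D_u|\le4\,b(F_u). \qedhere
\]
\end{proof}

\section{Proofs for Section~\ref{sec:approx}}
\label{app:approx}

\subsection{Comparable weights}

We use the following standard consequence of the description of the matching polytope.

\begin{lemma}[Rounding small fractional values]
\label{lem:rounding}
Suppose $0\le y_e\le\gamma$ for every edge and $y(E_v)\le1$ for every vertex. Then the support of $y$ contains a matching of weight at least $(1-\gamma)\ip{w}{y}$.
\end{lemma}

\begin{proof}
By \citet{edmonds1965}, a nonnegative vector is a convex combination of matchings if its sum at each vertex is at most one and its sum inside each vertex set of odd size $s$ is at most $(s-1)/2$.

If $s-1\ge1/\gamma$, the sum of $y$ inside such a set is at most $s/2\le(1+\gamma)(s-1)/2$. Otherwise it is at most $\gamma s(s-1)/2\le(1+\gamma)(s-1)/2$. Thus $y/(1+\gamma)$ is a convex combination of matchings, and $1/(1+\gamma)\ge1-\gamma$.
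\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparable}]
We may assume that $S$ is nonempty. Set
\[
    \sigma=\gamma r,\qquad
    \tau=\frac{\gamma\sigma^3}{W^2},\qquad
    b=(1-\gamma)a,\qquad
    \bar w=\max_{e\in S}w_e.
\]
Then \eqref{eq:batch} reads $R\tau p\ge\log(1/\gamma)$, which is at least one. The assumption on the weights gives
\begin{equation}
    \bar w\,b(E)\le W\ip{w}{b}.
    \label{eq:aspect}
\end{equation}
Divide $S$ into crucial and noncrucial edges:
\[
    F=\{e\in S:\ e\in J\text{ or }q_e>\tau p_e\},\qquad L=S\setminus F.
\]
Every $e\in L$ satisfies $0<b_e\le q_e\le\tau p_e\le\tau$.

\paragraph{Step 1: Matching the crucial edges.}
Take $Z$ from Proposition~\ref{prop:variance}. It is independent of the simulations. An edge of $F\setminus J$ is absent from $H_R$ with probability at most $\exp(-R\tau p)\le\gamma$. Therefore
\begin{equation}
    \E\bigl[w\bigl(Z\cap(J\cup H_R)\bigr)\bigr]\ge(1-\gamma)\ip{w}{b}_F.
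    \label{eq:crucial}
\end{equation}

Let $X_v=A_v-Y_v$ indicate that $v$ is present and not covered by $Z$, and let $m_v=\E X_v=r_v-b(F_v)$. Applying \eqref{eq:capacity} to $N$ gives $b(F_v)+b(L_v)\le(1-\gamma)r_v$. Hence
\begin{equation}
    m_v\ge\sigma+b(L_v).
    \label{eq:slack}
\end{equation}

\paragraph{Step 2: Assigning fractional values to the noncrucial edges.}
For $e=uv\in L$, define
\[
    f_e=\frac1R\sum_{j=1}^R\mathbf 1\{e\in M_j\},\qquad
    g_e=\frac{b_e}{q_e}\cdot\frac{f_eB_e}{p_e},\qquad
    x_e=g_e\,\frac{X_uX_v}{m_um_v}.
\]
Put $x_e=0$ outside $L$. If $x_e>0$, then $e\in H_R\cap\G$ and $Z$ covers neither endpoint of $e$.

The vector $g$ depends only on the simulations and on $(B_e)_{e\in L}$, so it is independent of $X$. Since $\E f_e=q_e$ and $\E f_e^2\le q_e^2+q_e/R$, we have
\begin{equation}
    \E g_e=b_e,\qquad
    \E g_e^2\le\frac{b_e^2}{p_e}+\frac{b_e}{Rp_e}\le2\tau b_e.
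    \label{eq:g-moments}
\end{equation}
Distinct edges $e,e'$ with a common endpoint never belong to the same $M_j$. For such edges $\E[f_ef_{e'}]\le q_eq_{e'}$, and hence
\begin{equation}
    \Cov(g_e,g_{e'})\le0.
    \label{eq:g-covariance}
\end{equation}

\paragraph{Step 3: Bounding the total variance over neighborhoods.}
Consider any coefficients $0\le c_{uv}\le b_{uv}/m_v$, indexed by ordered pairs with $uv\in L$. We claim that
\begin{equation}
    \sum_u\Var\Bigl(\sum_{v:uv\in L}c_{uv}X_v\Bigr)\le\frac{28\,\tau\,b(E)}{\sigma}.
    \label{eq:summed-variance}
\end{equation}
The $A_v$ are independent and $\Var(A_v)\le r_v$. Together with part 2 of Proposition~\ref{prop:variance}, this bounds the left side by
\[
    2\sum_v(r_v+I_v)\sum_{u:uv\in L}c_{uv}^2
    \le2\tau\sum_v(r_v+I_v)\frac{b(L_v)}{m_v^2}.
\]
Now $r_v=m_v+b(F_v)$, while \eqref{eq:slack} gives $b(L_v)\le m_v$ and $m_v\ge\sigma$. Thus
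\[
    (r_v+I_v)\frac{b(L_v)}{m_v^2}\le\frac{b(L_v)+b(F_v)+I_v}{\sigma}.
\]
The numerators sum to at most $2b(E)+12b(F)\le14\,b(E)$, which proves \eqref{eq:summed-variance}.

\paragraph{Step 4: Bounding the expected fractional weight.}
Let $T_u=\sum_{v:uv\in L}c_{uv}X_v$ with $c_{uv}=w_{uv}b_{uv}/(\bar w\,m_v)$, and let $s_u=\sqrt{\Var(T_u)}$. Independence of $g$ and $X$ gives
\begin{equation}
    \E\ip{w}{x}=\ip{w}{b}_L+\frac{\bar w}{2}\sum_u\frac{\Cov(X_u,T_u)}{m_u}.
    \label{eq:mean-identity}
\end{equation}
We show that every vertex satisfies
\begin{equation}
    \frac{|\Cov(X_u,T_u)|}{m_u}
    \le2s_u\sqrt{\frac{b(F_u)}{r\sigma}}+\frac{8\tau\,b(F_u)}{r\sigma}.
    \label{eq:vertex-covariance}
\end{equation}

First suppose $m_u\le b(F_u)$. Then $2b(F_u)\ge r$. Since $\Var(X_u)\le m_u$, the left side is at most $s_u/\sqrt{m_u}\le s_u/\sqrt\sigma$, and \eqref{eq:vertex-covariance} follows.

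Now suppose $m_u>b(F_u)$. Then $m_u\ge r/2$. We have $\Var(Y_u)\le b(F_u)$, so $|\Cov(Y_u,T_u)|\le s_u\sqrt{b(F_u)}$. Also, $A_u$ is independent of every other $A_v$, and $c_{uv}\le\tau/\sigma$. Part 3 of Proposition~\ref{prop:variance} therefore gives $|\Cov(A_u,T_u)|\le4\tau b(F_u)/\sigma$. Adding these two bounds, dividing by $m_u$, and using $\sigma\le r$ proves \eqref{eq:vertex-covariance}.

Sum \eqref{eq:vertex-covariance} over $u$. The Cauchy--Schwarz inequality, \eqref{eq:summed-variance}, and $\sum_ub(F_u)\le2b(E)$ give
\[
    \sum_u\frac{|\Cov(X_u,T_u)|}{m_u}
    \le\left(2\sqrt{\frac{56\,\tau}{r\sigma^2}}+\frac{16\,\tau}{r\sigma}\right)b(E)
    \le\frac{16\gamma}{W}\,b(E).
\]
For the last inequality we used $\tau/(r\sigma^2)=\gamma^2/W^2$, $2\sqrt{56}\le15$, and $16\gamma\sigma\le1$. Substituting in \eqref{eq:mean-identity} and applying \eqref{eq:aspect} yields
\begin{equation}
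    \E\ip{w}{x}\ge\ip{w}{b}_L-8\gamma\ip{w}{b}.
    \label{eq:fractional-weight}
\end{equation}

\paragraph{Step 5: Bounding the overload at vertices.}
Let $\Lambda_u=\sum_{v:uv\in L}g_{uv}X_v/m_v$, so that $x(E_u)=X_u\Lambda_u/m_u$. By \eqref{eq:slack}, $\E\Lambda_u=b(L_u)\le m_u-\sigma$. The inequality $(z-\sigma)^+\le z^2/(4\sigma)$ then gives
\[
    (x(E_u)-1)^+
    \le\frac{(\Lambda_u-\E\Lambda_u-\sigma)^+}{\sigma}
    \le\frac{(\Lambda_u-\E\Lambda_u)^2}{4\sigma^2}.
\]
Conditioning on $X$ and using \eqref{eq:g-moments} and \eqref{eq:g-covariance}, we obtain
\[
    \Var(\Lambda_u)
    \le\Var\Bigl(\sum_{v:uv\in L}\frac{b_{uv}}{m_v}X_v\Bigr)
       +\sum_{v:uv\in L}\frac{2\tau b_{uv}}{m_v}.
\]
By \eqref{eq:summed-variance}, these variances sum to at most $32\tau b(E)/\sigma$. Consequently,
\begin{equation}
    \bar w\sum_u\E(x(E_u)-1)^+
    \le\frac{8\tau}{\sigma^3}\,\bar w\,b(E)
    \le8\gamma\ip{w}{b}.
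    \label{eq:overload}
\end{equation}

\paragraph{Step 6: Obtaining an integral matching.}
First reset $x_e$ to zero whenever $g_e>\gamma\sigma^2$. All remaining values are at most $\gamma$. By independence and \eqref{eq:g-moments}, the expected amount removed from an edge $e\in L$ is
\[
    \frac{\E x_e}{b_e}\,\E\bigl[g_e\mathbf 1\{g_e>\gamma\sigma^2\}\bigr]
    \le\frac{2\tau}{\gamma\sigma^2}\,\E x_e
    \le2\gamma\,\E x_e.
\]
Next visit the vertices in turn. At each overloaded vertex, decrease incident values until their sum is one. This removes at most $\sum_u(x(E_u)-1)^+$ in total, where $x$ denotes the original vector. Call the result $y$. Equations \eqref{eq:fractional-weight} and \eqref{eq:overload} give
\[
    \E\ip{w}{y}
    \ge(1-2\gamma)\E\ip{w}{x}-8\gamma\ip{w}{b}
    \ge\ip{w}{b}_L-18\gamma\ip{w}{b}.
\]

Lemma~\ref{lem:rounding} provides a matching in $H_R\cap\G\cap L$ that is vertex-disjoint from $Z$ and has weight at least $(1-\gamma)\ip{w}{y}$. Its union with $Z\cap(J\cup H_R)$ is a matching in $(J\cup H_R)\cap\G\cap S$. By \eqref{eq:crucial}, the expected weight of this union is at least
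\[
    (1-19\gamma)\ip{w}{b}\ge(1-20\gamma)\ip{w}{a}. \qedhere
\]
\end{proof}

\subsection{General weights}

Edges of weight zero play no role, and we ignore them. For an integer $k\ge3$ and $i\in\mathbb Z$, define the weight classes and their surrounding windows by
\[
    C_i=\{e:k^i\le w_e<k^{i+1}\},\qquad
    D_i=\bigcup_{|j-i|\le2}C_j.
\]
Only finitely many are nonempty, and weights within a window differ by a factor of at most $k^5$. The following deterministic lemma is a version of the composition lemma of \citet{bernstein2025}.

\begin{lemma}[Combining weight windows]
\label{lem:composition}
For all $Q\subseteq P\subseteq E$,
\begin{align}
    \sum_i\mu(P\cap D_i)&\le20\,\mu(P),
    \label{eq:window-sum}\\
    \mu(P)-\mu(Q)&\le\frac{40}{k}\,\mu(P)
       +\sum_i\bigl[\mu(P\cap D_i)-\mu(Q\cap D_i)\bigr].
    \label{eq:composition}
\end{align}
\end{lemma}

\begin{proof}
Write $\mu_j=\mu(P\cap C_j)$. Take an optimal matching in each $P\cap C_j$ with $j$ even. Scan their union from heavy to light, keeping each edge that meets no edge already kept. A kept edge $f\in C_j$ blocks at most two edges from each of the classes $j-2,j-4,\ldots$. Their total weight is at most $2k^{j-1}/(1-k^{-2})\le w_f$. Hence the even classes contribute at most $2\mu(P)$ to $\sum_j\mu_j$. The same holds for the odd classes, so
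\begin{equation}
    \sum_j\mu_j\le4\mu(P).
    \label{eq:class-sum}
\end{equation}
Each class lies in five windows, which gives \eqref{eq:window-sum}.

For \eqref{eq:composition}, let $K$ initially be an optimal matching in $P$. We process each nonempty class $C_i$ once. The step for $C_i$ adds only edges of $Q$ to $K$ and ensures that $K\cap C_i\subseteq Q$. The final matching is therefore contained in $Q$.

To process $C_i$, let $O$ be an optimal matching in $Q\cap D_i$. In each path or cycle of $K\triangle O$, number the edges of $O$ consecutively. Delete from $O$ the lightest of the $k$ residue classes modulo $k$, which may be empty. The remaining matching $O'$ satisfies $w(O')\ge(1-1/k)\,w(O)$, and every component of $K\triangle O'$ contains at most $2k$ edges of $K$.

Consider each component $\Gamma$ of $K\triangle O'$ that contains an edge of $K\cap C_i$. There are two cases.

If $\Gamma$ contains an edge $f\in K\cap C_j$ with $j\ge i+3$, delete from $K$ the edges of $\Gamma\cap C_i$. The loss is at most $2k^{i+2}\le2k^{i+2-j}w_f$. Distinct components contain distinct edges $f$, so these losses total at most
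\[
    2\sum_{j\ge i+3}k^{i+2-j}\mu_j.
\]

Otherwise, replace $K\cap\Gamma$ by $O'\cap\Gamma$. The removed edges outside $D_i$ each have weight below $k^{i-2}$. Together they weigh at most $2k^{i-1}$, which is at most $2/k$ times the weight of an edge of $K\cap\Gamma\cap C_i$. Over all such components, they cost at most $2\mu_i/k$.

To account for the removed edges inside $D_i$, modify $O'$ in the opposite direction. Replace $O'\cap\Gamma$ by $K\cap\Gamma\cap D_i$ on all components of the second kind. The result is a matching in $P\cap D_i$. Summing over these components therefore gives
\begin{align*}
    \sum_\Gamma\bigl[w(K\cap\Gamma\cap D_i)-w(O'\cap\Gamma)\bigr]
    &\le\mu(P\cap D_i)-w(O')\\
    &\le\mu(P\cap D_i)-\mu(Q\cap D_i)+\frac{\mu(P\cap D_i)}{k}.
\end{align*}

After this step, $K$ is still a matching in $P$, and $K\cap C_i\subseteq O'\subseteq Q$. Sum the three losses over $i$, using \eqref{eq:class-sum} and \eqref{eq:window-sum}. Apart from the sum in \eqref{eq:composition}, the total is at most
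\[
    \left(\frac{8}{k-1}+\frac8k+\frac{20}{k}\right)\mu(P)\le\frac{40}{k}\,\mu(P). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If all weights are equal and positive, apply Proposition~\ref{prop:comparable} with $N=M$, $J=\varnothing$, $W=1$ and $\gamma=\varepsilon/20$.

For general weights, set
\[
    k=\lceil460/\varepsilon\rceil,\qquad
    \gamma=\frac1k,\qquad
    R_0=\left\lceil\frac{k^{14}\log k}{r^3p}\right\rceil.
\]
Then $R_0$ satisfies \eqref{eq:batch} with $W=k^5$. For a suitable absolute constant $C$, condition \eqref{eq:budget} implies $R\ge kR_0$. Since additional simulations only enlarge the queried graph, it suffices to consider $R=kR_0$.

Divide the simulations into $k$ batches of size $R_0$. Let $M$ denote the policy applied to the actual market, independently of the simulations. For $0\le t\le k$, define
\[
    Q_t=H_{tR_0}\cap\G,\qquad
    P_t=Q_t\cup M,\qquad
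    \Phi_t=\sum_i\E[\mu(Q_t\cap D_i)],
\]
where $H_0=\varnothing$. Note that $\E[\mu(P_t)]\ge\ip{w}{q}$ for every $t$.

\paragraph{Step 1: Bounding the gain from one batch.}
Fix $t<k$ and a window $D_i$, and condition on $H_{tR_0}=J$. Let $N$ be a maximum-weight matching in $P_t\cap D_i$. This is a policy. It can use an edge outside $J$ only when that edge belongs to $M$, so its marginals satisfy $a_e\le q_e$ outside $J$. Apply Proposition~\ref{prop:comparable} to the next batch and average over $J$. This gives
\[
    \E[\mu(Q_{t+1}\cap D_i)]\ge(1-20\gamma)\,\E[\mu(P_t\cap D_i)].
\]
Summing over $i$ and using \eqref{eq:window-sum}, we obtain
\[
    \sum_i\E[\mu(P_t\cap D_i)]\le\Phi_{t+1}+400\gamma\,\E[\mu(P_t)].
\]
Together with \eqref{eq:composition} for $Q_t\subseteq P_t$, this yields
\begin{equation}
    \E[\mu(P_t)]-\E[\mu(Q_t)]
    \le440\gamma\,\E[\mu(P_t)]+\Phi_{t+1}-\Phi_t.
    \label{eq:progress}
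\end{equation}

\paragraph{Step 2: Choosing a batch with a small gain.}
If $\E[\mu(Q_k)]\ge\ip{w}{q}$, the theorem holds. Otherwise \eqref{eq:window-sum} gives $\Phi_k\le20\ip{w}{q}$. Since $\Phi_0=0$, some $t<k$ satisfies
\[
    \Phi_{t+1}-\Phi_t\le20\gamma\ip{w}{q}\le20\gamma\,\E[\mu(P_t)].
\]
For this $t$, inequality \eqref{eq:progress} implies
\[
    \E[\mu(Q_k)]\ge\E[\mu(Q_t)]
    \ge(1-460\gamma)\,\E[\mu(P_t)]
    \ge(1-\varepsilon)\ip{w}{q}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:edgewise}]
Let $\mathcal K\subseteq\mathbb R^E$ be the set of vectors of edge probabilities attained by rules of the stated kind. There are finitely many possible observations, so $\mathcal K$ is a polytope. For each nonnegative weight vector $w$, the maximum of $\ip{w}{z}$ over $z\in\mathcal K$ is $\E[\mu(H_R\cap\G)]$, computed with those weights.

Suppose no vector in $\mathcal K$ dominates $(1-\varepsilon)q$. Then $(1-\varepsilon)q$ lies outside the closed convex set $\mathcal K-\mathbb R_+^E$. A separating hyperplane gives a vector $w\ge0$ with
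\[
    \max_{z\in\mathcal K}\ip{w}{z}<(1-\varepsilon)\ip{w}{q}.
\]
This contradicts Theorem~\ref{thm:main}, which applies to every weight vector with the policy $M$ held fixed.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $d$ be the smallest positive integer with $(1-p)^d\le16\varepsilon$, and put $\delta=(1-p)^d$. Since $p\le1/2$ and $16\varepsilon<1$, we have $8\varepsilon<\delta\le16\varepsilon$. Start with the complete bipartite graph $K_{n,n}$, which we call the core, and attach $d$ pendant edges to each core vertex. Call a core vertex \emph{exposed} if none of its pendant edges is realized. Core vertices are exposed independently with probability $\delta$, and independently of the core edges.

We first estimate the benchmark as $n\to\infty$. Match each unexposed core vertex along a pendant edge, and take a maximal realized matching among the exposed vertices. With probability tending to one, each side has $\delta n+o(n)$ exposed vertices. For fixed $\eta>0$, the probability that some two sets of at least $\eta n$ core vertices on opposite sides have no realized edge between them is at most $4^n(1-p)^{\eta^2n^2}$, which tends to zero. The maximal matching therefore has expected size $\delta n-o(n)$, and
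\[
    \E[\mu(\G)]\ge2n(1-\delta)+\delta n-o(n).
\]
Also $\mu(\G)\le2n$, because every edge meets the core.

Now consider a matching in $H\cap\G$. At most one of its edges meets each unexposed core vertex. Every other edge is a realized core edge with two exposed endpoints. Since $H$ has at most $n\Delta$ core edges and is independent of $\G$,
\[
    \E[\mu(H\cap\G)]\le2n(1-\delta)+n\Delta p\delta^2.
\]
For $n$ sufficiently large in terms of $\varepsilon$ and $p$, the approximation guarantee thus requires
\[
    n\Delta p\delta^2\ge\delta n-2\varepsilon n-o(n)\ge\frac{\delta n}{2}.
\]
It follows that $\Delta\ge1/(2p\delta)\ge1/(32\varepsilon p)$.
\end{proof}

\end{document}
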